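\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lt}{\mathfrak{L}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\pl}{\mu_{\mathrm{pl}}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{Vol}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rmk}{Remark}[section]
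\numberwithin{equation}{section}

\title[$L$-functions of large degree in natural density]{Non-vanishing and critical zeros of $L$-functions of large degree, in natural density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\epsilon>0$ and let $n$ be large. We prove that $L(1/2,\Pi)\neq0$ for a proportion at least $1-\epsilon$ of the Maass newforms $\Pi$ on $\PGL(n)$ of prime level $q$ and bounded eigenvalue. On average, the same proportion of their zeros up to height $\log q$ are simple and on the critical line. The forms are counted without weights, no unproved hypothesis is used, and $q$ runs through an infinite set of primes.

We also prove, for every $n\ge3$ and along all primes, that $L(1,\Pi,\Ad)$ is bounded above and below in probability, with constants independent of $n$.
\end{abstract}

\maketitle

\part{Introduction}

\section{Motivation}

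The zeros of a typical cuspidal $L$-function should be simple, critical, and different from $1/2$. Mollified moments confirm such statements for a positive proportion of a family. The proportion is limited by the length of the mollifier that one can handle.

\subsection{Conductor-aspect families of large rank}
There are about $q^{n-1}$ newforms of prime level $q$ and bounded eigenvalue on $\PGL(n)$, while their conductor is only about $q$. Jana and Nunes \cite{JN} point to the growth of the family as a reason why moment problems should get easier with $n$, and they evaluate a cuspidal analogue of the $2(n-1)$-th moment. We ask what this imbalance says about zeros as $n\to\infty$. The first obstacle is that the off-diagonal terms in the Kuznetsov formula vanish only for Dirichlet polynomials of length up to about $q$, however large $n$ is.

\subsection{Counting without weights}
The second obstacle is that relative trace formul{\ae} weight $\Pi$ by $1/L(1,\Pi,\Ad)$. The adjoint $L$-function has conductor $q^{2n-2}$, so its value at $1$ feels the primes up to $q^{cn}$. A weighted proportion tending to $1$ with $n$ says little about the number of forms, unless this value is controlled with constants \emph{independent of $n$}.

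\section{Main results}

Let $R$ exceed the bottom of the tempered spectrum of the Laplacian on $\PGL_n(\R)/\mathrm{PO}(n)$, and let $q$ be prime. Let $\F=\F(n,R,q)$ be the set of cuspidal automorphic representations of $\PGL_n(\A_\Q)$ of conductor $q$ that are spherical at infinity with eigenvalue at most $R$. We write $\rho=\beta+i\gamma$ for non-trivial zeros.

\begin{thm}\label{thm1}
For every $\epsilon>0$ there are an integer $n_0$ and an infinite set of primes $\mathcal Q$ with the following property. Fix $n\ge n_0$ and $R$. Let $q\in\mathcal Q$ be sufficiently large and $|t|\le\log q$. Then at least $(1-\epsilon)|\F|$ of the $\Pi\in\F$ satisfy both of the following:
\begin{itemize}
\item $L(1/2+it,\Pi)\ne0$;
\item every zero of $L(s,\Pi)$ with $|\gamma-t|\le(\epsilon\log q)^{-1}$ is simple and has $\beta=1/2$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm2}
One may choose $n_0$ and $\mathcal Q$ so that, for $n,R,q$ as above and $1\le T\le\log q$, also
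\[\frac1{|\F|}\sum_{\Pi\in\F}\#\{\rho:\ |\gamma|\le T,\ \rho\text{ is multiple or }\beta\ne1/2\}\le\epsilon\,T\log q.\]
\end{thm}

Here zeros are counted with multiplicity. Each $L(s,\Pi)$ has $\sim\frac T\pi\log q$ zeros with $|\gamma|\le T$ when $T\to\infty$ in this range. The next result holds in every rank and along all primes.

\begin{thm}\label{thm3}
There is an absolute constant $c$ such that, for all $n\ge3$, all $R$ and all $V\ge1$,
\[\limsup_{q\to\infty}\frac1{|\F|}\#\{\Pi\in\F:\ L(1,\Pi,\Ad)\notin[V^{-1},V]\}\le cV^{-1/3}.\]
\end{thm}

\begin{rmk}
The set $\mathcal Q$ avoids the levels influenced by a possible Landau--Siegel zero on $\GL(k)$, for $k$ bounded in terms of $\epsilon$. If there are no such zeros, then $\mathcal Q$ can be the set of all primes; see \S\ref{sec:near1}. We give no rate for $n_0(\epsilon)$, and we do not obtain density exactly one in any fixed rank.
\end{rmk}

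\subsection{Comparison with other work}
\begin{enumerate}
\item Non-vanishing theorems in arbitrary rank are due to Tsuzuki \cite{Ts}, Yang \cite{Ya} and Jana--Nunes \cite{JN}. They do not give a positive proportion. For $n=3$ and prime level, Wang--Wang \cite{WW} obtain the harmonic proportion $1/2-\epsilon$, and they leave open the removal of the weights.
\item Harmonic weights were removed on $\GL(2)$ by Luo \cite{Lu} and Kowalski--Michel \cite{KM}, and on $\GL(3)$ at level one by Buttcane--Zhou \cite{BZ}. We need a comparison that is uniform in the rank.
\item More than two thirds of the zeros of $\zeta(s)$ are simple and critical \cite{AF}; for families see \cite{CIS}. We know of no published unconditional proportion arbitrarily close to one over a number field.
\item That arbitrarily long mollifiers would place almost all zeros on the line is an idea of Farmer \cite{Fa}. Our substitute is an upper bound for a negative second moment, of the size conjectured by Gonek \cite{Go} for $\zeta(s)$. Orthogonality up to length about $q$ is due to Blomer \cite{Bl}.
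\end{enumerate}

\subsection{High-level sketch}
A Dirichlet polynomial corresponds to a Poincar\'e series on the space of lattices with a level structure. As in the treatment of the orbit $\xi^\perp$ in \cite{JN}, its off-diagonal terms come from lattices with a very short vector. Cusp forms are negligible on most such lattices, and the remaining ones form a small set $\Cc$.

We use $\Cc$ twice. First, a volume computation shows that it is harmless on average over all Fourier coefficients up to length $q^{n/10}$. This controls $L(1,\Pi,\Ad)$.

Second, for length $q^K$ with $n$ much larger than $K$, the values on $\Cc$ only see correlations of the coefficients with forms on $\GL(k)$, $k\le K$, of very small conductor. We construct mollifiers for which these correlations vanish. To do so unconditionally we alter the coefficients at the primes, and we show that the alteration is small in probability. Through the explicit formula, the mollifiers become truncations of a product $\prod_\rho(1-\kappa x_\rho)^{-1}$ with mean square $O(1/(1-\kappa))$ for $0<\kappa<1$. A zero off the line, a multiple zero, or a zero at the chosen point would make this product too large.

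\section{Basic notations}

We put $\ell=\log q$ and $\xi_m=(\log m)/\ell$. The prime $q$ tends to infinity after all other parameters are fixed. A constant is \emph{absolute} if it is independent of those parameters once $q$ is large in terms of them. A quantity is \emph{negligible} if it is $O(q^{-B})$ with $B$ as large as we please. The successive minima of a lattice $\Lt$ are $\nu_i(\Lt)$, and its dual is $\Lt^*$. We freely use the bound $\frac12-\frac1{n^2+1}$ towards the Ramanujan conjecture, at all places \cite{LRS,MS}.

\section{Preliminaries and set-up}

In this section and the next, implied constants may depend on $n$ and on the function $W$ below.

\subsection{Dirichlet polynomials}
A \emph{polynomial} $D$ is an element of $\bigotimes_{p\ne q}\mathbb C[x_{p,1},\dots,x_{p,n}]^{S_n}$, and $D(\Pi)$ is its value at the Satake parameters of $\Pi$. A monomial of degree $d_p$ at each $p$ has \emph{length} $\prod p^{d_p}$, and the length of $D$ is the largest that occurs. We write $a(p^i)=\sum_jx_{p,j}^i$, and $a_\Pi(p^i)$ for its value.

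Let $\|D\|$ be the norm in $L^2(\prod_p\SU(n))$. Modulo the relations $\prod_jx_{p,j}=1$ we have $D=\sum c_\lambda s_\lambda$. Here $\lambda=(\lambda_p)$ runs over tuples of partitions with fewer than $n$ parts, and $s_\lambda$ is the product of Schur polynomials, whose length we denote by $|\lambda|$. Then $\|D\|^2=\sum|c_\lambda|^2$.

\subsection{Lattices}
Let $G=\PGL_n(\R)$, with upper unipotent subgroup $U$. Let $\Gamma_0(q)$ and $\Gamma_\infty$ be the subgroups of $\PGL_n(\Z)$ whose last row is respectively congruent modulo $q$, and equal, to $(0,\dots,0,*)$. To $g\in G$ we attach
\[\Lt=\Z^ng,\qquad v=e_ng,\qquad \Lt'=\Lt+\Z v/q.\]
Up to homothety, $X=\Gamma_0(q)\backslash G$ is the space of pairs $\Lt\subset\Lt'$ of index $q$, and $Y=\Gamma_\infty\backslash G$ is the space of pairs $(\Lt,\pm v)$ with $v$ primitive. The fibre of $Y\to X$ consists of the \emph{admissible} $\pm v$, those with $\Lt'=\Lt+\Z v/q$. On $Y$ we scale so that $|v|=1$, and we let $\overline\Lt$ be the projection of $\Lt$ to $v^\perp$.

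\subsection{Poincar\'e series}
Let $\psi$ be the standard generic character of $U$. Fix a spherical $W\in C_c^\infty(U\backslash G,\overline\psi)$ of $L^2$-norm one. With $t_\lambda=\prod_p\diag(p^{\lambda_p})$ and $\delta$ the modular character, put
\[F_\lambda(g)=\delta(t_\lambda)^{-1/2}\sum_{\gamma\in U(\Z)\backslash\Gamma_\infty}W(t_\lambda\gamma g),\qquad F_D=\sum c_\lambda F_\lambda,\qquad P_D=\sum_{\pm v\text{ admissible}}F_D(\Lt,v).\]
Unfolding on the mirabolic subgroup gives
\begin{equation}\label{isom}
\|\mathfrak DF_D\|_{L^2(Y)}=\|\mathfrak DW\|\,\|D\|
\end{equation}
for every $\mathfrak D$ in the enveloping algebra.

Let $\phi_\Pi$ be the newform of norm one in $L^2(X)$, and define the \emph{harmonic weight} $w(\Pi)=|\int_XP_1\phi_\Pi|^2$. Unfolding and Shintani's formula \cite{Sh} give $\int P_D\phi_\Pi=D(\Pi)\int P_1\phi_\Pi$. Hence
\begin{equation}\label{bessel}
\sum_{\Pi\in\F}w(\Pi)|D(\Pi)|^2\le\|P_D^{\rm cusp}\|^2 .
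\end{equation}

If $F_\lambda(\Lt,v)\ne0$, then $\Lt$ has a sublattice $\Lt_1\ni v$ of index $|\lambda|$ such that $(\Lt_1,v)$ lies in a fixed compact subset of $Y$. Let $Y_N$ be the set of pairs having such a sublattice of index at most $N$. On $Y_N$,
\begin{equation}\label{supp}
N^{-1}\ll\operatorname{covol}\Lt=\operatorname{covol}\overline\Lt\ll1,\qquad \nu_n(\Lt),\ \nu_{n-1}(\overline\Lt)\ll1 .
\end{equation}

\part{The geometric side and the adjoint $L$-value}

\section{The off-diagonal terms}

\begin{lem}\label{short}
If $D$ has length at most $q^{9/10}$, then $\sum_\F w|D|^2\le\|D\|^2$.
\end{lem}

\begin{proof}
Suppose that admissible vectors $v\ne\pm v'$ both contribute to $P_D$, with indices $m\ge m'$. If $|v|=1$ then $|v'|\ll1$. As $v$ and $v'$ are proportional modulo $q\Lt$, the lattice $\Lt\cap(\R v+\R v')$ has covolume $\ll1/q$. Intersecting it with $\Lt_1$ shows that its covolume is $\gg1/m$, a contradiction. So $\|P_D\|=\|F_D\|=\|D\|$.
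\end{proof}

Now let $q\le N\le q^{n/10}$, and put $\varepsilon=1/(100n^3)$ and $\Delta=N^{1/n}q^{2n\varepsilon}$. We call $(\Lt,\Lt')$ \emph{active} if there are $x\in\Lt'\setminus\Lt$ and $\theta\in\Lt^*\setminus\Lt'^*$ with
\[|x|\le q^{n\varepsilon}\nu_1(\Lt'),\qquad|\theta|\le q^{n\varepsilon}\nu_1(\Lt^*).\]
Then $\theta(v)\neq0$ and $\theta(x)\in q^{-1}\Z\setminus\Z$. On $Y_N$ we have $\nu_1(\Lt^*)\ll N^{1/n}$. So, after a choice of sign, active points of $Y_N$ satisfy
\begin{equation}\label{active}
|\theta|\le\Delta,\qquad 1\le c:=\theta(v)\le\Delta,\qquad\nu_1(\Lt')\gg(q\Delta)^{-1}.
\end{equation}
Let $\mult(\Lt,v)$ be the number of admissible $\pm v'$ with $|v'|\le\Delta$. Let $\Cc\subset Y_N$ be the set of active points with $\mult\ge2$. Projecting $v'/q\in\Lt'$ to $v^\perp$ gives
\begin{equation}\label{shortvec}
\nu_1(\overline\Lt)\le\Delta/q\quad\text{on }\Cc.
\end{equation}

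\begin{lem}\label{sieve}
If $D$ has length at most $N$, then
\[\sum_\F w|D|^2\le2\|D\|^2+\int_\Cc\mult\cdot|F_D|^2.\]
If $N=q^K$ with $K$ an integer and $\Delta^{2K+4}\le q$, then this is $\ll\Delta^{2K+2}\|D\|^2$.
\end{lem}

\begin{proof}
Let $\|D\|=1$ and $f=P_D^{\rm cusp}$. By \eqref{isom} and the Sobolev inequality, every derivative of $f$ is $\ll q^{O(1)}$ near the image of $Y_N$, with an exponent independent of the derivative. We claim that $f$ is negligible at the inactive points of this image.

Suppose that there is no $x$. Since $\Lt'$ has a basis of vectors of length $\ll\nu_n(\Lt')$, there is a least $j$ with $\nu_{j+1}(\Lt')>q^\varepsilon\nu_j(\Lt')$. The span $V$ of the first $j$ minima satisfies $V\cap\Lt'\subset\Lt$. Thus the shears $1+h$, for $h\in\operatorname{Hom}(\Lt'/(V\cap\Lt'),V\cap\Lt')$, preserve both lattices. These $h$ form a lattice in $\operatorname{Hom}(\R^n/V,V)$ with a basis of norm $\ll q^{-\varepsilon}$. On the quotient torus $f$ has mean zero by cuspidality, and its other Fourier coefficients have negligible sum. If there is no $\theta$, the same argument applies to $\Lt'^*\subset\Lt^*$. This proves the claim.

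Since $\|f\|^2=\langle P_D,f\rangle$, we get $\|f\|^2\le\int_{\rm active}|P_D|^2+o(1)$. By \eqref{supp}, any two vectors contributing to $P_D$ at a given point have lengths in ratio at most $\Delta$. The first assertion follows from Cauchy--Schwarz, unfolding and \eqref{bessel}.

For the second, $\mult\ll\prod_i\bigl(1+\Delta/(q\nu_i(\Lt'))\bigr)$. Each factor is $\ll\Delta^2$ by \eqref{active}. As $\operatorname{covol}\Lt'\gg q^{-K-1}$ and $\nu_n(\Lt')\ll1$, at most $K+1$ of the minima are below $\Delta/q$.
\end{proof}

On average over $\lambda$, the set $\Cc$ is harmless in a much longer range.

\begin{prop}\label{volume}
For $n\ge3$ and $N=q^{n/10}$ we have
\[\sum_{|\lambda|\le N}\frac1{|\lambda|}\int_\Cc\mult\cdot|F_\lambda|^2\ll q^{-1/2}.\]
\end{prop}

\begin{proof}
Consider a dyadic range $|\lambda|\asymp N'$, so that $\operatorname{covol}\Lt\asymp1/N'$. Let $u_1,\dots,u_{n-1}$ be a reduced basis of $\overline\Lt$, of lengths $\asymp\nu_i:=\nu_i(\overline\Lt)$. Let $u_i+b_iv\in\Lt$ be lifts, with $b\in(\R/\Z)^{n-1}$. Up to variables in compact sets, the Haar measure is
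\[\ll N'\prod_{i<j}\frac{\nu_i}{\nu_j}\ \prod_i\frac{\mathrm d\nu_i}{\nu_i}\d b.\]
Apply the Sobolev inequality and \eqref{isom} to an arbitrary combination of these $F_\lambda$. This bounds $\sum_{|\lambda|\asymp N'}|F_\lambda(\Lt,v)|^2$ by a constant times the number of automorphisms of $\Lt$ of bounded norm that fix $v$. Since $\nu_{n-1}\ll1$, this number is $\ll\prod_{i<j}\nu_j/\nu_i$. It cancels the density above.

It remains to integrate $\mult\cdot1_\Cc$ over $b$. Let $I=\{i:\nu_i\le\Delta/q\}$, which is non-empty by \eqref{shortvec}. Counting the short vectors of $\Lt'$ by their projections gives $\mult\ll\Delta\prod_{i\in I}\Delta/(q\nu_i)$. Since $\theta(u_i+b_iv)\in\Z$, each $cb_i$ is within $O(\Delta\nu_i)$ of an integer. Summing over $c\le\Delta$, we see that $b$ lies in a set of measure $\ll\Delta\prod_{i\in I}\Delta\nu_i$. The $b$-integral is therefore $\ll\Delta^2(\Delta^2/q)^{|I|}\le\Delta^4/q$.

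The integrals over $1/N\ll\nu_i\ll1$ and the dyadic sum cost $O(\ell^n)$, and $\Delta^4\le q^{0.41}$.
\end{proof}

\section{Removal of the harmonic weights}

In this section $n\ge3$ and the implied constants are absolute unless marked.

\begin{prop}\label{adjoint}
We have $\sum_\F w(\Pi)L(1,\Pi,\Ad)^{4/3}\ll1$.
\end{prop}

\begin{proof}
We use a decomposition of the primes in the manner of Harper \cite{Ha} and Radziwi{\l}{\l}--Soundararajan \cite{RS}. Put $\Lc=n\ell$, $s=1+1/\Lc$, and $b(p^i)=|a_\Pi(p^i)|^2/i$ for $p\ne q$. The conductor of $\Pi\times\tilde\Pi$ is at most $q^{2n}$, and its Euler factor at $q$ is $1+o(1)$ at $s$. The Hadamard factorization gives
\[L(1,\Pi,\Ad)\ll(s-1)L(s,\Pi\times\tilde\Pi),\qquad\sum_mb(m)m^{-s}\log m\ll\Lc .\]
For $j\ge21$ let $B_j$ be the set of prime powers prime to $q$ with $4^{-j-1}\Lc<\log m\le4^{-j}\Lc$. Put $Y_j=\frac43\sum_{m\in B_j}b(m)/m$. It follows that
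\[Y_j\ll4^j,\qquad L(1,\Pi,\Ad)^{4/3}\ll\Lc^{-4/3}\exp\Bigl(\sum_jY_j\Bigr).\]

Let $r_j=\lfloor4^j/j^2\rfloor$, and call $j$ \emph{bad} if $Y_j>r_j/10$. Since $Y_j\ll_n|B_j|$, a bad $j$ has $4^{-j}\Lc>\frac12\log\Lc$. In particular all $m\in B_j$ then exceed $\Lc^{1/8}$. If $j$ is not bad, then $e^{Y_j}\le(1+2^{-r_j})E_j$, where $E_j=\sum_{i\le r_j}Y_j^i/i!$. Separating cases by the largest bad index, we obtain
\begin{equation}\label{harper}
\exp\Bigl(\sum_jY_j\Bigr)\ll\prod_iE_i+\sum_{j:\ 4^j<2\Lc/\log\Lc}e^{O(4^j)}\Bigl(\frac{10Y_j}{r_j}\Bigr)^{k_j}\prod_{i>j}E_i,\qquad k_j=\lfloor4^j/20\rfloor .
\end{equation}

The right side has the form $\sum c_D|D(\Pi)|^2/l_D$, where $c_D\ge0$ and $D$ is a product of power sums of length $l_D\le q^{n/10}$. Moreover $\sum_{l_D=l}c_D\|D\|^2\le q^{o(1)}$. This follows from $|a(m)|\le n$ on $\SU(n)$, the divisor bound, and
\[e^{O(4^j)}k_j!\,(10/r_j)^{k_j}\le e^{O(4^j\log j)}=q^{o(1)}.\]
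Only those $\lambda$ for which $l_D/|\lambda|$ is an $n$-th power occur in $D$. Apply Lemma \ref{sieve} to each $D$. By Cauchy--Schwarz and Proposition \ref{volume}, the integrals over $\Cc$ contribute $o(1)$ in total.

It remains to integrate \eqref{harper} over $\prod_p\SU(n)$. By the Frobenius character formula, the joint moments of the $b(m)$ there are at most those of independent exponential variables of mean one; cf.\ \cite{DS}. In that model any product of distinct $E_i$ has mean at most $\prod_m(1-\frac4{3m})^{-1}\ll\Lc^{4/3}$. With $u=\min(k_j,\Lc^{1/8}/4)\gg4^{j/8}$, the mean of $e^{uY_j}$ is $e^{O(u)}$. So the mean of $(10Y_j/r_j)^{k_j}$ is at most
\[k_j!\,\Bigl(\frac{10}{ur_j}\Bigr)^{k_j}e^{O(u)}\le\bigl(O(j^24^{-j/8})\bigr)^{k_j}.\]
This is summable against $e^{O(4^j)}$, and we conclude by independence.
\end{proof}

\begin{prop}\label{transfer}
Let $0<\delta\le1/2$. There is a choice of $W$ such that, for all large $q$, some $\F'\subset\F$ with $|\F'|\ge(1-\delta)|\F|$ satisfies
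\begin{equation}\label{pointwise}
|\F|^{-1}\ll w(\Pi)L(1,\Pi,\Ad)\qquad(\Pi\in\F').
\end{equation}
Consequently, for every function $f$ on $\F$,
\begin{equation}\label{holder}
\frac1{|\F|}\sum_{\F'}|f|\ll\Bigl(\sum_\F w|f|^4\Bigr)^{1/4}.
\end{equation}
\end{prop}

\begin{proof}
We quote three results. Let $\pl$ be the spherical Plancherel measure.
\begin{itemize}
\item The Whittaker transform $W\mapsto\hat W$ extends to an isometry from the spherical part of $L^2(U\backslash G,\overline\psi)$ onto $L^2(\pl)$ \cite[Ch.~15]{Wa}. The function $h=|\hat W|^2$ extends continuously to the generic unitary spherical representations.
\item Rankin--Selberg theory \cite[\S4]{LM} gives
\[w(\Pi)=(1+o(1))\frac{\zeta(2)\cdots\zeta(n)\,h(\Pi_\infty)}{\vol(X)\,L(1,\Pi,\Ad)},\]
where $1+o(1)$ is the local factor at $q$.
\item The discrete spectrum of $X$, divided by $\vol(X)$, converges to $\pl$ on bounded Jordan measurable sets \cite{FL}. Residual forms are non-tempered and oldforms are $O_{n,R}(1)$ in number, so the same holds for newforms.
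\end{itemize}
Let $\Omega$ be the tempered spectrum up to $R$, so that $|\F|\sim\pl(\Omega)\vol(X)$. Choose $W$ with $\hat W$ within $\delta/4$ of $\pl(\Omega)^{-1/2}1_\Omega$ in $L^2(\pl)$. Let $\F'$ be defined by the open condition $h(\Pi_\infty)>1/(4\pl(\Omega))$. It has the required size, and \eqref{pointwise} holds. H\"older's inequality and Proposition \ref{adjoint} give \eqref{holder}.
\end{proof}

From now on $W$ is chosen in this way. Taking $f=1$ shows that $\sum_\F w\gg1$. We write $\P$ and $\E$ for probability and expectation on $\F$ with respect to the normalized weights $w$.

\part{Long mollifiers}

Fix an integer $K\ge1$. In this part the implied constants depend only on $K$, unless stated otherwise.

\section{Zeros near the edge of the critical strip}\label{sec:near1}

Let $C$ be large, and now put $\Lc=\log C$. Let $\Sc$ be the set of unitary cuspidal representations of $\GL_k(\A)$, $k\le K$, with analytic conductor at most $C$ and central character trivial on $\R_{>0}$. We use the basic properties of Rankin--Selberg $L$-functions collected in \cite[\S\S2--3]{ST}, together with the following.
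\begin{itemize}
\item[(R1)] We have $|\Sc|\ll C^{O(1)}$. For $\sigma\in\Sc$ and $0\le x\le1$, the product $\prod_{\tau\in\Sc}L(s,\sigma\times\tilde\tau)$ has $\ll C^{O(x)}$ zeros with $\beta\ge1-x$ and $|\gamma|\le C^3$. This is the unconditional log-free estimate of Pascadi--Thorner \cite[\S1]{PT}.
\item[(R2)] All these zeros have $1-\beta\ge C^{-O(1)}$ \cite{Br}.
\end{itemize}

The first lemma is the argument of Hoffstein--Ramakrishnan \cite{HR}.

\begin{lem}\label{unique}
For every sufficiently small $c_0>0$, the product in {\rm(R1)} has at most one zero with $\beta\ge1-c_0/\Lc$ and $|\gamma|\le C^4$.
\end{lem}

\begin{proof}
Suppose that $\rho_i$ is such a zero of $L(s,\sigma\times\tilde\tau_i)$ for $i=1,2$. Put $\tau_0=\sigma$, $\gamma_0=0$, $d=\sqrt{c_0}/\Lc$ and $\Sigma=\sigma\boxplus\sigma\boxplus\tau_1|\cdot|^{-i\gamma_1}\boxplus\tau_2|\cdot|^{-i\gamma_2}$. Let $P_{ij}=d^2/(d^2+(\gamma_i-\gamma_j)^2)$ if $\tau_i=\tau_j$, and $P_{ij}=0$ otherwise.

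Expand $-d\frac{L'}L(1+d,\Sigma\times\tilde\Sigma)\ge0$ by Hadamard's formula. The poles contribute $6+4P_{01}+4P_{02}+2P_{12}$, and the conductor contributes $O(\sqrt{c_0})$. The zeros contribute at most $-8-4P_{01}-4P_{02}-8P_{12}+O(\sqrt{c_0})$, on keeping only those that come from $\rho_1,\rho_2$ and their conjugates. This is a contradiction.
\end{proof}

If this zero exists and has $|\gamma|\le C^3$, we call it \emph{exceptional} and put $\eta_\sigma=(1-\beta)\Lc$. Otherwise we put $\eta_\sigma=1$. By conjugation, the exceptional zeros match some elements of $\Sc$ in pairs, possibly with themselves. The next lemma is a Deuring--Heilbronn phenomenon, proved by Bombieri's method \cite{Bo}.

\begin{lem}\label{DH}
Every non-exceptional zero of the product in {\rm(R1)} with $|\gamma|\le C^3$ satisfies $(1-\beta)\Lc\gg\log(e/\eta_\sigma)$.
\end{lem}

\begin{proof}
We may assume that $\eta=\eta_\sigma$ is small. Let $\rho_1$ be the exceptional zero, belonging to $L(s,\sigma\times\tilde\sigma')$, and put $\Sigma=\sigma\boxplus\sigma'|\cdot|^{-i\gamma_1}$. By Lemma \ref{unique}, $\gamma_1=0$ if $\sigma'=\sigma$, and
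\[L(s,\Sigma\times\tilde\Sigma)=\sum_l\frac{r(l)}{l^s}=\Bigl(\frac{s-\beta_1}{s-1}\Bigr)^dH(s),\qquad d\in\{2,4\},\]
with $H$ entire and non-zero for $|s-1|\le c_0/\Lc$. Hence $|H(s)|\asymp|H(1)|$ on the disc of half that radius.

Let $S(x)=\sum r(l)l^{-1}e^{-l/x}\ge\frac12$. Shift the contour in its Mellin integral to $\Re s=\frac12$, and compute the residue on the boundary of the smaller disc. For $x\le C^{O(1)}$ this gives
\[S(x)=H(1)(1+O(\eta))+O(C^{O(1)}x^{-1/2}).\]
Let $y$ be a large fixed power of $C$. By (R2), $S(x)=S(y)(1+O(\eta))$ for $y\le x\le C^{O(1)}$. Thus $\sum_{y^2<l\le xy^2}r(l)/l\ll\eta S(y)$, while $\sum_{l\le y^2}r(l)/l\gg S(y)$. Now $r\cdot\log$ is the convolution of the non-negative functions $r$ and $\Lambda a_{\Sigma\times\tilde\Sigma}$. Therefore
\begin{equation}\label{lacunary}
\sum_{y^2<m\le C^{O(1)}}\frac{\Lambda(m)a_{\Sigma\times\tilde\Sigma}(m)}m\ll\eta\Lc .
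\end{equation}

Let $\rho_0$ be a non-exceptional zero of $L(s,\sigma\times\tilde\tau)$, and put $u=1-\beta_0>c_0/\Lc$ and $s_0=1+u+i\gamma_0$. By (R2) we may assume that $u$ is small. Consider
\[T_j=\frac{u^{j+1}}{j!}\Bigl|\Bigl(\frac{L'}L\Bigr)^{(j)}(s_0,\Sigma\times\tilde\tau)\Bigr|.\]
In Hadamard's formula each pole is paired with an exceptional zero at distance $1-\beta_1$, and the pair contributes $O(j\eta)$. There are $O(u\Lc)$ other zeros within $200u$ of $s_0$, including $\rho_0$ at distance $2u$. The remaining zeros contribute $O(u\Lc\,200^{-j})$.

The S\'os--Tur\'an inequality \cite[\S4]{ST} states that for at most $J$ complex numbers $z_i$ there is $k\in[J,2J]$ with $|\sum z_i^k|\ge(|z_1|/50)^k$. Take $J=\lceil A'u\Lc\rceil$ with $A'$ a large constant. We find $j\asymp J$ with $T_j\gg100^{-j}-O(j\eta)$.

On the other hand,
\[T_j\le u\sum_m\frac{\Lambda(m)|a_{\Sigma\times\tilde\tau}(m)|}m\,e_j(u\log m),\qquad e_j(x)=\frac{x^je^{-x}}{j!}\le1 .\]
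We have $e_j(x)\le110^{-j}$ for $x\le j/300$, and $e_j(x)\le110^{-j}e^{-x/2}$ for $x\ge20j$. These ranges contribute $O(j\,110^{-j})$. In the middle range $\log m\asymp A'\Lc$. There the ramified primes contribute $O(\eta)$ by (R2), and the others contribute $O(j\eta^{1/2})$ by Cauchy--Schwarz and \eqref{lacunary}. Hence $100^{-j}\ll j\eta^{1/2}$, which proves the lemma.
\end{proof}

Call $C$ \emph{good} if no $L(s,\sigma)$ with $\sigma\in\Sc$ has a zero with $|\gamma|\le C^3$ and $\beta>1-c_0/(2\Lc)$. There are arbitrarily large good $C$, by a device of Maier \cite{Ma}. Indeed, if $C$ is not good because of $\beta$, increase $C$ until $1-\beta=c_0/(2\log C)$, and apply Lemma \ref{unique} to the trivial representation $\mathbf 1$. An offending zero is real, again by Lemma \ref{unique}. So in the absence of Landau--Siegel zeros every large $C$ is good, for small $c_0$.

Let $A=A(K)\ge100$ be large; it will be fixed in Proposition \ref{assemble}. From now on we assume that
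\begin{equation}\label{admissible}
C\text{ is good},\qquad C^A\le q\le C^{2A},\qquad n\ge6A(K+1)^3 .
\end{equation}
Let $\mathcal Q_K$ be the infinite set of primes $q$ that arise. We take $N=q^K$, so that $\Delta^{3(K+1)^2}\le C$.

\section{A dual system on the primes}

Let $\m$ be the measure with mass $\Lambda(m)/(m\ell)$ at each power $m$ of a prime $p>C$, $p\ne q$. We regard a function of $\xi$ as a function of $m$ through $\xi_m$. The small constants $c>0$ below depend only on $K$.

\begin{lem}\label{dual}
Fix $B$. For $\sigma\in\Sc$ there are linear maps $S_\sigma:L^2([\frac14,K])\to L^2(\m)$ of norm $\ll\eta_\sigma^{-1/2}$, which enlarge supports in $\xi$ by $O(C^{-2}\ell^{-1})$, with the following properties.
\begin{enumerate}
\item If $\tau\in\Sc$, $|\Re s|\le n$ and $|\Im s|\le C$, then
\[\int(S_\sigma g)(m)\,a_\tau(m)m^s\d\m=\delta_{\sigma\tau}\int g(\xi)q^{s\xi}\d\xi+O(q^{-B}\|g\|).\]
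\item If $g=g_0e^{-i\omega\xi}$, with $g_0\in C_c^\infty((\frac14,K))$ fixed and $|\omega|\le2\ell^2$, then in $L^2(\m)$
\[g=S_{\mathbf 1}g-\sum_{\sigma\in\Sc}\ \sum_{\substack{L(\rho,\sigma)=0\\|\gamma|\le C^3}}S_\sigma\bigl(g\,q^{(\rho-1)\xi}\bigr)+O(C^{-1}).\]
\end{enumerate}
\end{lem}

\begin{proof}
Take a partition of unity $\sum\chi_I=1$ on $[\frac14,K]$ by translates of a non-negative bump function, rescaled to intervals $I$ of length $\asymp C^{-2}\ell^{-1}$. Below, $P$ denotes a polynomial in $\xi$ of degree at most $J$, where $J$ is large in terms of $n,A,B$. Put $\|P\|_I^2=\int\chi_I|P|^2\d\xi$. The explicit formula for $L(s,\sigma\times\tilde\tau)$ gives
\begin{equation}\label{gram}
\int\chi_IP\overline{P'}a_\sigma\overline{a_\tau}\d\m=\int\chi_IP\overline{P'}\Bigl(\delta_{\sigma\tau}-\sum_{|\gamma|\le C^3}q^{(\rho-1)\xi}\Bigr)\d\xi+O_J\bigl(C^{O(1)}q^{-c}\|P\|_I\|P'\|_I\bigr).
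\end{equation}
The error accounts for the omitted prime powers and the trivial zeros, and its exponents do not depend on $J$. The higher zeros are negligible by partial integration.

For $E=\sum_\sigma P_\sigma\overline{a_\sigma}$ we deduce that
\begin{equation}\label{lower}
\int\chi_I|E|^2\d\m\gg\sum_\sigma\eta_\sigma\|P_\sigma\|_I^2 .
\end{equation}
To see this, bound each term coming from a zero by the arithmetic-geometric mean inequality, using $\xi\ge\frac18$. The diagonal and the exceptional zero leave the coefficient $1-q^{(\beta_1-1)/8}\gg\eta_\sigma$ in front of $\|P_\sigma\|_I^2$. The other zeros remove $\sum q^{(\beta-1)/8}\ll(\eta_\sigma/e)^{cA}$, by (R1) and Lemma \ref{DH}. For large $A$ this is harmless, and so is the error term, by (R2).

By \eqref{lower} there is a unique $E_I$ of the above form such that
\[\int\chi_IE_Ia_\tau P\d\m=\delta_{\sigma\tau}\int\chi_IgP\d\xi\qquad\text{for all }\tau\text{ and }P,\]
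and it satisfies $\int\chi_I|E_I|^2\d\m\ll\eta_\sigma^{-1}\int\chi_I|g|^2\d\xi$. Put $S_\sigma g=\sum_I\chi_IE_I$. The claims on norm and support follow. For (1), replace $q^{s\xi}$ on each $I$ by its Taylor polynomial, with error $O_J(q^{2nK}C^{-J})$.

For (2), replace $g$ on $I$ by its Taylor polynomial. This is a function of the form $E$, because $a_{\mathbf 1}=1$. By \eqref{gram} with $\tau=\mathbf 1$, its pairings with all $\chi_Ia_\sigma P$ agree with those of the asserted combination of the $E_I$, up to the error in \eqref{gram}. By \eqref{lower} and (R2), the total difference has norm $O_J(C^{O(1)}q^{-c})$. This suffices for large $A$.
\end{proof}

\section{Orthogonality beyond the diagonal range}

For a function $f$ on the support of $\m$, supported on $\xi\le K$, put
\[\mathcal X(f)=\frac1\ell\sum_m\frac{f(m)\Lambda(m)a(m)}{\sqrt m}.\]
A product of such polynomials of length at most $q^K$ has degree at most $2AK<n$ at each prime. Its norm may therefore be computed by treating the $a(p^i)$ as independent complex Gaussians of variance $i$ \cite{DS}. In this sense $\mathcal X(f)$ is Gaussian, of variance $\int\xi|f|^2\d\m$.

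Let $\varphi$ be bounded and supported in $[\frac14,\frac12]$. For $\sigma\in\Sc$ and $j\le K$ define polynomials by
\begin{equation}\label{newton}
p_j(\sigma,\varphi)=-\mathcal X(S_\sigma\varphi^{*j}),\qquad\sum_{j\ge0}h_j(\sigma,\varphi)\kappa^j\equiv\exp\Bigl(\sum_{j\ge1}p_j(\sigma,\varphi)\frac{\kappa^j}j\Bigr)\pmod{\kappa^{K+1}}.
\end{equation}
The $h_j$ are our mollifiers. The length of $h_j$ is at most $2q^{j/2}$.

\begin{prop}\label{long}
Take $B$ in Lemma \ref{dual} large in terms of $n$. If $D=\sum_{j\le K}c_jh_j(\sigma,\varphi)$ with $|c_j|\le1$, then
\[\E|D|^2\ll\|D\|^2+q^{-1},\]
with an absolute constant.
\end{prop}

\begin{proof}
By Lemma \ref{sieve} it suffices to show that $F_D$ is negligible on $\Cc$. In this proof the constants may depend on $n$ and $W$, and the exponents in $q^{O(1)}$ do not depend on $B$.

\emph{Step 1: restriction to $\GL(n-1)$.} The function $F_D$ is the restriction to $G$ of an adelic Poincar\'e series over the rational mirabolic subgroup. For $D=s_\lambda$, its seed at $p$ is the spherical Whittaker function supported on the double coset of $p^{\lambda_p}$, with value $\delta^{1/2}(p^{\lambda_p})$ there.

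Take a point of $\Cc$, and rotate it so that $v=e_n$. Write $\mathbf u(b)=\left(\begin{smallmatrix}I&b\\&1\end{smallmatrix}\right)$. Using the covector $\theta$ of \eqref{active}, we can represent the point as
\[\mathbf u(b)\diag(g_0,1)\mathbf u(b'),\qquad b\in c^{-1}\Z^{n-1},\qquad b'=-c^{-1}\theta|_{v^\perp},\quad|b'|\le\Delta,\]
where the rows of $g_0$ are a basis of $\overline\Lt$. The value to be bounded is $\Phi_D(g_0)$, where
\[\Phi_D(g)=F_D\bigl(\diag(g,1)\,\mathbf u(b')_\infty\mathbf u(-b)_{\rm fin}\bigr),\qquad g\in\GL_{n-1}(\A).\]
This function is left $\GL_{n-1}(\Q)$-invariant, and right invariant under the principal congruence subgroup of level $c$. Its derivatives of order $i$ are $\ll\Delta^iq^{O(1)}$.

On $\GL_{n-1}(\Q_p)$ the seed for $\lambda_p$ is $|\det|^{1/2}$ times the analogous seed of rank $n-1$. The primes occurring in $D$ exceed $c$. So Shintani's formula in rank $n-1$ gives $\Phi_D=T_D\Phi_1$. Here $T_D$ is the Hecke operator whose Satake transform is obtained from $D$ by setting $x_{p,n}=0$, and then inverting and rescaling the other variables.

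\emph{Step 2: the constant term.} Let $\nu_i=\nu_i(\overline\Lt)$, and let $k$ be least with $\nu_{k+1}>\Delta^3\nu_k$. By \eqref{shortvec}, $\nu_i\le\Delta^{3i}/q$ up to this gap. Hence \eqref{supp} and $\Delta^{3(K+1)^2}\le C$ show that $k$ exists and $k\le K$. Take the last $k$ rows of $g_0$ to span the same space as the first $k$ minima.

The shears along this space that are trivial modulo $c$ have a basis of norm $\ll c\Delta^{-3}\le\Delta^{-2}$. As in Lemma \ref{sieve}, $\Phi_D(g_0)$ therefore differs negligibly from its constant term along the parabolic of type $(n-1-k,k)$. After a rotation, we regard this constant term as a function of $(g_1,g_2)\in\GL_{n-1-k}\times\GL_k$. It is evaluated at a point with $|\det g_2|\le q^{-3k/4}$.

On constant terms the power sum $a(m)$ acts as $m^\alpha a^{(1)}(m)+m^{\alpha'}a^{(2)}(m)$. Here $a^{(1)},a^{(2)}$ are the corresponding Hecke operators on the two factors, and $\alpha,\alpha'$ are real of size at most $n/2$. As $p_j$ is linear in the power sums, \eqref{newton} shows that $h_j$ acts as $\sum_ih^{(1)}_{j-i}h^{(2)}_i$. The operators $h^{(1)}_{j-i}$ have mass $q^{O(1)}$. It thus suffices to show that each $h_i^{(2)}\Psi$ is negligible at $g_2$. Here $\Psi$ is the constant term of $\Phi_1$, viewed as a function on $\GL_k(\A)$ with the first variable frozen arbitrarily.

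\emph{Step 3: the case $i\le k$.} Since $F_1$ is compactly supported on $Y$, the function $\Phi_1$ is supported on lattices with first minimum $\gg1$. So $\Psi$ is supported on $|\det|\gg1$. The operator $h_i^{(2)}$ changes $|\det|$ by a factor at most $2q^{k/2}$. Hence $h_i^{(2)}\Psi(g_2)=0$.

\emph{Step 4: the case $i>k$.} Cut $\Psi$ off smoothly to a range $q^{-O(1)}\le|\det|\le q^{O(1)}$ containing all the points involved, and expand it spectrally on $\GL_k(\Q)\backslash\GL_k(\A)$. Each derivative costs only $\Delta$, so the spectrum with infinitesimal character of size greater than $\Delta^2$ is negligible.

Any other representation that occurs has cuspidal support $\{\sigma_r|\cdot|^{s_r}\}$, with at most $k$ members, $|\Re s_r|\le k/2$ and $\Im s_r\ll\Delta^2$. The conductor of $\sigma_r$ divides $c^K$. So its analytic conductor is $\ll\Delta^{3K}$, and $\sigma_r\in\Sc$. By Lemma \ref{dual}(1), for each $j\le K$ the operator $p_j^{(2)}$ acts on this representation by
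\[-\sum_{r:\ \tilde\sigma_r=\sigma}z_r^j+O(q^{-B}),\qquad z_r=\int\varphi(\xi)q^{(\alpha'+1/2-s_r)\xi}\d\xi\ll q^{O(1)}.\]
Hence $h_i^{(2)}$ acts by the coefficient of $\kappa^i$ in $\prod_r(1-z_r\kappa)$, up to $O(q^{O(1)-B})$. This coefficient vanishes, because $i>k$.

So $h_i^{(2)}\Psi$ has negligible $L^2$-norm, and the same argument applies to its derivatives. The point $g_2$ has height $q^{O(1)}$, and the Sobolev inequality finishes the proof.
\end{proof}

\part{Endgame}

Fix $|t|\le\ell$ and put $Q=q^{1/(200n)}$. Let $\Zc=\Zc(\Pi)$ be the multiset of the numbers $z=(\rho-\frac12-it)\ell$ with $|\Im z|\le Q/2$, where $\rho$ runs over the zeros of $L(s,\Pi)$. It is symmetric under $z\mapsto-\bar z$.

\section{A first bound for the zeros}

We need a density estimate of Selberg's type \cite{Se}. It uses only short mollifiers, and its constants are absolute.

\begin{lem}\label{apriori}
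There is a function $M\ge2$ on $\F$ with $\E M^2\ll1$ and the following property. For every real $y$, the points of $\Zc$ with $|\Im z-y|\le1$ have $|\Re z|\ll\log(M(2+|y|))$, and their number is $\ll\log(M(2+|y|))$.
\end{lem}

\begin{proof}
Let $\lambda(m)$ and $\mu(m)$ be the coefficients of $L$ and $1/L$. For $\Psi$ smooth on $[0,\infty)^2$ and zero for $\xi_1+\xi_2>0.8$, and $t'\in\R$, put
\[D_\Psi=\sum_{m,d}\lambda(m)\mu(d)(md)^{-1/2-it'}\Psi(\xi_m,\xi_d).\]
We claim that $\E|D_\Psi|^2\ll\|\Psi\|^2_{C^J}$ for an absolute $J$.

Extend $e^{\xi_1+\xi_2}\Psi$ to a compactly supported function on $\R^2$ of comparable norm, and apply Fourier inversion. This writes $D_\Psi$ as a superposition of the products $\prod_{p<q}L_p(s_1)/L_p(s_2)$, with $s_j=\frac12+it'+(1+iy_j)/\ell$. With $\alpha_j=p^{-s_j}$, the factor at $p$ has the Schur expansion
\[1+(\alpha_1-\alpha_2)\sum_{i\ge1}\sum_{0\le j<n}\alpha_1^{i-1}(-\alpha_2)^js_{(i,1^j)}.\]
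Its mean square on $\SU(n)$ is $1+O(|\alpha_1-\alpha_2|^2+p^{-3/2})$. By Mertens' theorem the product has norm $\ll(2+|y_1-y_2|)^{O(1)}$. The claim follows from Lemma \ref{short}.

Let $V$ be smooth, equal to $1$ on $(-\infty,0.55]$ and to $0$ on $[0.6,\infty)$. Put $\tilde V(z)=-\int V'(\xi)e^{z\xi}\d\xi$. Let $z=u+iy$ with $|u|\le\ell$ and $|y|\le Q$, and put $s=\frac12+it+z/\ell$ and $u_\pm=\max(\pm u,0)$. The ratio $\mathcal G(s)=L(s,\Pi)/L(1-s,\tilde\Pi)$ has modulus one on the critical line. By Phragm\'en--Lindel\"of, $|\mathcal G(s)|\le q^{1.02(1/2-\Re s)}$ when $\Re s\le\frac12$ is bounded and $|\Im s|\le Q$. Shifting contours gives, with negligible error,
\[L(s,\Pi)=\sum_m\frac{\lambda(m)V(\xi_m)}{m^s}-\int_{(-1-u_+)}\mathcal G\Bigl(s+\frac{z'}\ell\Bigr)\sum_m\frac{\overline{\lambda(m)}V(\xi_m)}{m^{1-s-z'/\ell}}\,\frac{\tilde V(z')\d z'}{2\pi iz'}.\]
Here the cutoff in the dual sum is inserted on a contour far to the left.

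Put $Z(z)=L(s,\Pi)\sum_d\mu(d)d^{-s}V(3\xi_d)$. The first sum above gives $D_\Psi$ with $\Psi=V(\xi_1)V(3\xi_2)e^{-u(\xi_1+\xi_2)}$. Since $\lambda$ and $\mu$ are inverse under convolution, subtracting $1$ amounts to subtracting $V(6\xi_1+6\xi_2)e^{-u(\xi_1+\xi_2)}$ from $\Psi$. This leaves a function supported on $\xi_1+\xi_2\ge0.09$. In the integral we take absolute values and conjugate the sum over $m$, which again gives a $D_\Psi$. There $\mathcal G\ll e^{2u_-}$ apart from a negligible range, and $\tilde V(z')\ll_je^{-u_+/2}(1+|\Im z'|)^{-j}$. The claim now gives
\[\E|Z(z)-1|^2\ll\varpi(u):=e^{-u_+/10+5u_-}.\]

Define $M^2=4+\iint|Z-1|^2\varpi(u)^{-1}(1+|z|)^{-3}\d u\d y$, the integral being over our rectangle. Then $\E M^2\ll1$. By subharmonicity, $|Z-1|\ll M(1+|z|)^{3/2}\varpi(u)^{1/2}$ at distance at least $1$ from the boundary.

We may assume that $|y|\le Q/2+1$. Let $r$ be a large absolute multiple of $\log(M(2+|y|))$. If $r>\ell/10$, the lemma follows from the usual count of zeros in a unit interval. Otherwise $|Z-1|\le\frac12$ for $r\le u\le\ell/2$ near height $y$. Together with the symmetry, this bounds $|\Re z|$. Jensen's formula on the disc of centre $r+iy$ and radius $8r$ bounds the number of points.
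\end{proof}

\section{Assembling everything}

Fix a probability density $\varphi\in C_c^\infty((\frac14,\frac12))$. For real $y$ put
\[x_z(y)=\int\varphi(\xi)e^{(z-iy)\xi}\d\xi,\qquad\mathbf p_j(y)=\sum_{z\in\Zc}x_z(y)^j,\qquad\varphi_y(\xi)=\varphi(\xi)e^{-i(t\ell+y)\xi}.\]

\begin{prop}\label{assemble}
If $A=A(K)$ is large enough, the following hold under \eqref{admissible}, for large $q$ and $|y|\le K$.
\begin{enumerate}
\item With probability at least $1-1/K$, we have $|\mathbf p_j(y)-p_j(\mathbf 1,\varphi_y)(\Pi)|\le1/K$ for all $j\le K$.
\item For $0<\kappa<1$ and $\mathcal J\subset\{0,\dots,K\}$, we have, with an absolute constant,
\[\E\Bigl|\sum_{j\in\mathcal J}\kappa^jh_j(\mathbf 1,\varphi_y)\Bigr|^2\ll\frac1{1-\kappa}.\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) Put $g=\varphi_y^{*j}$. The explicit formula gives
\[\mathbf p_j(y)=-\frac1\ell\sum_m\frac{\Lambda(m)a_\Pi(m)}{\sqrt m}g(\xi_m)+o(1),\]
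since the trivial zeros and those omitted from $\Zc$ contribute $o(1)$. The powers of $q$ also contribute $o(1)$. The powers of the primes $p\le C$ form a polynomial of norm $O_n(Cq^{-1/8})$. By the last part of Lemma \ref{sieve}, it tends to zero in probability. The same holds for the error term in Lemma \ref{dual}(2). So, up to $o(1)$ in probability,
\[\mathbf p_j(y)=p_j(\mathbf 1,\varphi_y)-\sum_\sigma\sum_\rho p_j(\sigma,\varphi_\rho),\qquad\varphi_\rho=\varphi_y\,q^{(\rho-1)\xi}.\]

Put $\vartheta_\rho=\eta_\sigma^{-1/2}q^{(\beta-1)/4}$, so that $\|S_\sigma\varphi_\rho^{*j}\|\ll\vartheta_\rho$. As $C$ is good, $1-\beta\ge c_0/(2\log C)$. We also have $\eta_\sigma^{-1}\ll C^{O(1-\beta)}$. This is clear if $\rho$ is the exceptional zero of $\sigma$, and otherwise it is Lemma \ref{DH}. So $\vartheta_\rho\ll q^{(\beta-1)/8}$ for large $A$, and (R1) gives
\begin{equation}\label{sparse}
\sum_\sigma\sum_\rho\vartheta_\rho^{1/2}\ll e^{-cA}.
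\end{equation}

By the Gaussian rule, $\|h_j(\sigma,\varphi_\rho)\|\ll\vartheta_\rho$ for $1\le j\le K$. Note that $\vartheta_\rho\ge q^{-1/4}$. Proposition \ref{long} shows that all these $h_j$ are at most $\vartheta_\rho^{1/2}$ in size, outside an event of probability $O(\vartheta_\rho)$. Newton's identities then give $p_j(\sigma,\varphi_\rho)\ll\vartheta_\rho^{1/2}$. The union bound and \eqref{sparse} prove (1).

(2) By Lemma \ref{dual}(2) and \eqref{sparse}, $\|S_{\mathbf 1}g-g\|\ll e^{-cA}+o(1)$. By the prime number theorem, the covariances of the $p_j(\mathbf 1,\varphi_y)$ are thus within $O(e^{-cA})+o(1)$ of $\int\xi\varphi^{*i}\varphi^{*j}\d\xi\ge0$. By Proposition \ref{long}, it suffices to prove the bound for Gaussians with exactly these covariances.

For such Gaussians the covariances of the $h_j$ are non-negative as well. So we may extend the sum to all $j\ge0$, which gives the upper bound
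\[\exp\int\xi\Bigl(\sum_j\frac{\kappa^j\varphi^{*j}(\xi)}j\Bigr)^2\d\xi=\exp\Bigl(\frac1\pi\iint_{\Re z>0}\Bigl|\frac{\kappa\hat\varphi'(z)}{1-\kappa\hat\varphi(z)}\Bigr|^2\Bigr),\qquad\hat\varphi(z)=\int\varphi(\xi)e^{-z\xi}\d\xi,\]
by Plancherel's theorem. We may assume that $\kappa\ge\frac12$. Away from $z=0$ we have $|\hat\varphi|\le1-c$, and $\hat\varphi'$ is square-integrable. Near $0$ the integrand is $(1+O(|z|))|z+d|^{-2}$, with $0<d\asymp1-\kappa$. The exponent is therefore $\log\frac1{1-\kappa}+O(1)$.
\end{proof}

Call $\Pi$ \emph{$H$-regular} at $t$ if $0\notin\Zc$ and all $z\in\Zc$ with $|\Im z|\le H$ are simple and purely imaginary.

\begin{prop}\label{harmonic}
For all $\epsilon',H>0$ there is a $K$ with the following property. Fix $n\ge6A(K+1)^3$, $R$ and $\delta$. Then for all large $q\in\mathcal Q_K$ and all $|t|\le\ell$, the form $\Pi$ is $H$-regular at $t$ with probability at least $1-\epsilon'$.
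\end{prop}

\begin{proof}
Otherwise there is a counterexample for each $K$, with $q$ as large as we please. By Lemma \ref{apriori} the laws of $(M,\Zc)$ along this sequence are tight, for the vague topology on multisets. Passing to a subsequence and using Skorokhod's theorem, we may assume that they converge almost surely. The limit $\Zc_\infty$ is symmetric and obeys the bounds of Lemma \ref{apriori}.

For every $i$ we have
\[x_z(y)\ll_ie^{|\Re z|}(1+|\Im z-y|)^{-i}.\]
So $\sum_z|x_z(y)|$ converges, uniformly along the sequence, and each $\mathbf p_j(y)$ converges to the power sum of $\Zc_\infty$. Define an entire function of $\kappa$, and the Taylor coefficients of its reciprocal, by
\[\mathcal D(\kappa,y)=\prod_{z\in\Zc_\infty}(1-\kappa x_z(y)),\qquad\mathcal D(\kappa,y)^{-1}=\sum_{j\ge0}\mathbf h_j(y)\kappa^j.\]
By \eqref{newton} and Proposition \ref{assemble}(1), the $h_j(\mathbf 1,\varphi_y)$ converge jointly in law to the $\mathbf h_j(y)$. By Fatou's lemma, Proposition \ref{assemble}(2) holds for the $\mathbf h_j(y)$ and every finite $\mathcal J$.

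Taking $\mathcal J=\{j\}$ and $\kappa=1-1/(j+1)$ gives $\E|\mathbf h_j(y)|^2\ll j+1$. Almost surely, then, the series converges for $|\kappa|<1$ and all rational $y$. This forces $|x_z(y)|\le1$ for all $z\in\Zc_\infty$ and, by continuity, for all real $y$. The choice $y=\Im z$ gives $\Re z\le0$. By symmetry $\Zc_\infty\subset i\R$.

Another application of Fatou's lemma gives
\begin{equation}\label{negative}
\E\,(1-\kappa)|\mathcal D(\kappa,y)|^{-2}\ll1\qquad(0<\kappa<1,\ y\in\R).
\end{equation}
If $0\in\Zc_\infty$, then $\mathcal D(\kappa,0)\ll1-\kappa$, so the quantity averaged in \eqref{negative} tends to infinity as $\kappa\to1$. This event therefore has probability zero.

If $iy_0$ is a multiple point, then $\mathcal D(\kappa,y)\ll(1-\kappa)^2$ for $|y-y_0|\le1-\kappa$. The same quantity, integrated over any neighbourhood of $y_0$, then tends to infinity. Integrating \eqref{negative} over bounded intervals shows that this event also has probability zero.

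Thus $\Zc_\infty$ almost surely consists of simple non-zero imaginary points. Along the sequence, the points with $|\Im z|\le H$ stay in a compact set. If multiple points, or pairs $z\ne-\bar z$, occurred infinitely often among them, they would produce a multiple point of $\Zc_\infty$. So almost surely $\Pi$ is eventually $H$-regular, a contradiction.
\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{pointwise}, Proposition \ref{adjoint} and Lemma \ref{short} with $D=1$,
\[\frac1{|\F|}\sum_{\Pi\in\F'}\bigl(L(1,\Pi,\Ad)^{1/3}+L(1,\Pi,\Ad)^{-1}\bigr)\ll1.\]
Apply Markov's inequality, let $q\to\infty$, and then let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Proposition \ref{harmonic} with $H=1+1/\epsilon$, and put $\mathcal Q=\mathcal Q_K$ and $n_0=\lceil6A(K+1)^3\rceil$. By \eqref{holder}, the proportion of $\Pi\in\F$ that are not $H$-regular at $t$ is at most $\delta+O(\epsilon'^{1/4})$. The constant is absolute, so we may choose $\delta$ and $\epsilon'$ in terms of $\epsilon$ alone.
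\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Each $\Pi$ has $O(T\ell)$ zeros with $|\gamma|\le T$, so $\F\setminus\F'$ contributes $O(\delta T\ell)$. Cover $[-T,T]$ by $O(T\ell)$ intervals $|\gamma-t|\le1/\ell$ with $|t|\le T$. Let $f$ count the zeros in one of them that are multiple or off the line. Then $f\ll\log M$ by Lemma \ref{apriori}, and $f=0$ if $\Pi$ is $H$-regular at $t$. So $\E f^4\ll\epsilon'^{1/2}$ by Cauchy--Schwarz. By \eqref{holder} the total is $O((\delta+\epsilon'^{1/8})T\ell)$, with an absolute constant. We conclude by taking $\delta$ and $\epsilon'$ small.
\end{proof}

\end{document}
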